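# Maximal sections of $\ell_p$-balls in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p>2$ and every codimension we find the sharp dimension-free upper bound on the volume of sections of the unit ball of $\ell_p^n$. For $p\ge p_0=26.265\ldots$ this identifies all maximal sections of dimension at least $n/2$. For every $p>2$ we also determine the exact maximal hyperplane sections when $n$ exceeds an absolute constant, and the exact maximal $k$-dimensional sections when $n/k$ is large. Finally, we prove the dual Meyer–Pajor theorem for projections of arbitrary dimension.

## 1. Results

For a $k$-dimensional subspace $H\subset\mathbb R^n$, of codimension $d=n-k$, put
$$A_p(H)=\frac{|B_p^n\cap H|}{|B_p^k|}.$$
For $2<p<\infty$ let
$$\alpha=\frac12-\frac1p,\qquad T_p=2^\alpha,\qquad G_p=\Big(\frac6\pi\,\frac{\Gamma(1+1/p)^3}{\Gamma(1+3/p)}\Big)^{1/2},\qquad M_p=\max(T_p,G_p).$$
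Here $T_p$ is the value of $A_p$ at $(e_1+e_2)^\perp$, and $G_p$ is the limit of its values at $(e_1+\dots+e_n)^\perp$. Oleszkiewicz [Ol] showed that $G_p>T_p$ exactly when $p<p_0=26.265\ldots$

### Previous results

For the cube, Ball [Ba1, Ba3] proved $A_\infty(H)\le2^{d/2}$, and Vu Khac Ky [Vu] recently found the maximal sections for all $n,k$.

For finite $p$, Meyer and Pajor [MP] showed that $A_p(H)$ is nondecreasing in $p$. Barthe [Bar2] proved $A_p(H)\le(n/k)^{\alpha k}$, which is sharp when $k$ divides $n$.

For hyperplanes, Eskenazis, Nayar and Tkocz [ENT] proved $A_p(H)\le T_p$ when $p\ge10^{15}$. After work of König [Kö], Brazitikos and Eskenazis [BE] proved $A_p(H)\le M_p$ for all $p>2$.

For $d\ge2$, the best dimension-free bound these results give is $\min(\sqrt2,e^\alpha)^d$. For $p<p_0$ they do not identify the maximal hyperplane in any fixed dimension $n\ge 3$.

### New results

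**Theorem 1.** *Let $2<p<\infty$. Every subspace $H\subset\mathbb R^n$ of codimension $d\ge1$ satisfies*
$$A_p(H)\le M_p^{\,d}.$$
*If $p\ge p_0$, equality holds exactly when $H$ is defined by $d$ equations $x_i=\pm x_j$ on disjoint pairs of coordinates. If $p<p_0$, the inequality is strict, and for each $d$ it is asymptotically sharp as $n\to\infty$.*

The case $d=1$ is the main theorem of [BE], and the limit $p\to\infty$ is Ball's bound.

Nayar and Tkocz [NT] conjectured that the maximal hyperplane undergoes a single phase transition in each dimension. We prove this for all but finitely many dimensions.

**Theorem 2.** *There is an absolute constant $n_0$ such that for each $n\ge n_0$ there is $p_n\in(2,p_0)$ with the following property. Up to permutations and signs, the maximal hyperplane sections of $B_p^n$ are given by*

- *$(e_1+\dots+e_n)^\perp$ alone, if $2<p<p_n$;*
- *$(e_1+e_2)^\perp$ alone, if $p_n<p<\infty$;*
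- *exactly these two, if $p=p_n$.*

In low dimensions the maximizers are the same as for the cube, even when $p<p_0$.

**Theorem 3.** *For every $p_1>2$ there is $m_0$ with the following property. Let $p_1\le p<\infty$ and $n=mk+r$, with $m\ge m_0$ and $0\le r<k$. Then*
$$\max_{\dim H=k}A_p(H)=\big(m^{k-r}(m+1)^r\big)^\alpha .$$
*The maximizers are exactly the spans of $k$ vectors with entries in $\{0,\pm1\}$ whose supports partition the coordinates into sets of size $m$ or $m+1$.*

Let $P_H$ denote the orthogonal projection onto $H$.

**Theorem 4.** *For every $k$-dimensional subspace $H$, the function $q\mapsto|P_HB_q^n|/|B_q^k|$ is nondecreasing on $[1,\infty]$. In particular, for $1\le q\le2$, coordinate projections of $B_q^n$ have maximal volume.*

Barthe and Naor [BN] proved Theorem 4 for hyperplanes. Ivanov [Iv] recently proved its last assertion for $q=1$.

The main new tool is Proposition 9, which deletes a coordinate from a *maximizing* subspace at the cost of a factor at most $M_p$. From [BE] we use only their one-dimensional integral inequalities.

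We do not compute $n_0$ or $m_0$. The exact maximum for $n/m_0<k<n/2$ with $k\nmid n$ remains open.

## 2. Preliminaries

Let $f_p(t)=\exp(-|2\Gamma(1+1/p)\,t|^p)$. This is a probability density, and
$$A_p(H)=\int_H\prod_i f_p(x_i)\,dx.$$
Thus $A_p$ is multiplicative under direct sums, with $A_p(\{0\})=1$.

Write $P=P_H$, $h_i=P_{ii}$ and $c_i=1-h_i$. Then
$$\sum_i h_i=k,\qquad \sum_i c_i=d,\qquad \sum_{j\ne i}P_{ij}^2=h_ic_i.$$

Put $\hat f(\xi)=\int f(t)e^{-2\pi it\xi}dt$ and $\psi_p(u)=\sqrt u\int_{\mathbb R}|\hat f_p|^u$. By Plancherel, $\psi_p(2)=T_p$. By [BE, Theorems 7 and 15],
$$\psi_p(u)<M_p\qquad(p>2,\ 2<u<\infty),\tag{1}$$
$$\psi_p(u)\le M_p\Big(1-\frac3{100}\,\frac{u-2}{u^2}\Big)\qquad(p>26,\ u\ge2).\tag{2}$$
In [BE], (1) is stated with $\le$, but the proof gives strict inequality. Indeed, their Lemma 11 is proved with strict inequalities for $p\le6$, and the convex function in their Proposition 12 is shown to have positive derivative at its left endpoint.

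**Lemma 5** (following [Ba3]). *If $d\geq 1$ and all $c_i\le\frac12$, then $A_p(H)\le\prod_{c_i>0}\psi_p(1/c_i)^{c_i}$.*

*Proof.* Write $(I-P)e_i=\sqrt{c_i}\,u_i$ with $|u_i|=1$. Then $\sum c_i\,u_i\otimes u_i$ is the identity on $H^\perp$. The geometric Brascamp–Lieb inequality gives
$$\int_{H^\perp}\prod_i|\hat f_p(\xi_i)|\,d\xi\le\prod_{c_i>0}\Big(\int|\hat f_p(\sqrt{c_i}\,t)|^{1/c_i}dt\Big)^{c_i}=\prod_{c_i>0}\psi_p(1/c_i)^{c_i}.$$
By Fourier inversion, $A_p(H)=\int_{H^\perp}\prod_i\hat f_p(\xi_i)\,d\xi$. ∎

Call $H$ a *maximizer* if it maximizes $A_p$ for its given $n$ and $k$. Let $x$ be a random point of $H$ with density proportional to $e^{-\|x\|_p^p}$, and write $\langle F\rangle=p\,\mathbb EF(x)$. The next lemma is the $\ell_p$ version of the first-order condition for the cube in [IT].

**Lemma 6.** *At a maximizer, for all $i,j$,*
$$\langle x_i\,x_j|x_j|^{p-2}\rangle=P_{ij},\qquad\langle|x_i|^p\rangle=h_i,\qquad|P_{ij}|\le h_i^{1-1/p}h_j^{1/p}.\tag{3}$$

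*Proof.* For any matrix $E$,
$$\int_{(I+tE)H}e^{-\|x\|_p^p}dx=\big(1+t\operatorname{tr}(PE)+O(t^2)\big)\int_He^{-\|x+tEx\|_p^p}dx.$$
The derivative at $t=0$ vanishes. Taking $E=e_je_i^{\mathsf T}$ gives the first identity, and $i=j$ gives the second. The inequality follows from Hölder's inequality and $P_{ij}=P_{ji}$. ∎

Define
$$\omega_p=\begin{cases}0.154\,(1-2/p),&2<p<18,\\0.02,&18\le p<25,\\0,&p\ge25.\end{cases}$$

**Lemma 7.** *The function $\Delta(b)=\log(G_{1/b}/T_{1/b})$ is strictly concave on $(0,\frac12]$. For $2<p<25$ we have $T_pe^{\omega_p/p}<G_p$, with a uniform gap when $p$ stays away from $2$.*

*Proof.* We have
$$\Delta''(b)=\frac32\sum_{l\ge1}\Big(\frac1{(l+b)^2}-\frac3{(l+3b)^2}\Big)<0.$$
Moreover $\Delta(\frac12)=0$, and
$$\Delta(\tfrac1{25})=0.001002\ldots,\qquad\Delta(\tfrac1{18})=0.00856\ldots,\qquad\Delta(\tfrac14)=0.04502\ldots$$
On the intervals $[\frac1{25},\frac1{18}]$, $[\frac1{18},\frac14]$, $[\frac14,\frac12]$, concavity therefore bounds $\Delta(b)$ below by $0.025b$, $0.15b$, $0.09(1-2b)$ respectively. On the same intervals, $b\,\omega_{1/b}$ is at most $0.02b$, $0.14b$, $0.077(1-2b)$. ∎

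## 3. Hölder's inequality for log-concave pairs

For $p\ge6$ put
$$\kappa=(p+1)^{-2/p},\qquad K_p=1+\frac2p+3\kappa,\qquad\beta=\frac{2+2/p}{K_p}.$$
If $U$ is uniform on $[-1,1]$, then $\kappa=\|U\|_p^2$. Hence $\frac13\le\kappa\le1$ and $\beta\le1$.

**Lemma 8.** *Let $(\xi,\zeta)$ be an origin-symmetric log-concave random vector with $\zeta\not\equiv0$. For $p\ge6$,*
$$\mathbb E\,\xi^2|\zeta|^{p-2}\le\beta\,(\mathbb E|\xi|^p)^{2/p}(\mathbb E|\zeta|^p)^{1-2/p}+(1-\beta)\frac{(\mathbb E\,\xi\zeta|\zeta|^{p-2})^2}{\mathbb E|\zeta|^p}.$$

*Proof.* Let $z$ have the law of $\xi/\zeta$ under the probability measure reweighted by $|\zeta|^p$. The assertion becomes
$$\operatorname{Var}z\le\beta\big(\|z\|_p^2-(\mathbb Ez)^2\big).\tag{4}$$
This is trivial if $\xi$ is a multiple of $\zeta$. Otherwise $(\xi,\zeta)$ has an even log-concave density $F$. By Ball's theorem [Ba2], $v\mapsto(\int_0^\infty t^{p+1}F(tv)\,dt)^{-1/(p+2)}$ is a norm on $\mathbb R^2$. So $z$ has density proportional to $N^{-p-2}$, where $N(z)$ is the norm of $(z,1)$. In particular, $N$ is positive and convex.

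For $y\ge\min N$, write $\{N\le y\}=[\mu(y)-w(y),\mu(y)+w(y)]$. By the layer-cake formula, $z$ has the law of $\mu(y)+w(y)U$, where $y$ is independent of $U$ and has density proportional to $w(y)y^{-p-3}$. Set $v=\frac13\mathbb Ew^2$. Then
$$\operatorname{Var}z=\operatorname{Var}\mu+v.\tag{5}$$

*Step 1: $\operatorname{Var}\mu\le(1+2/p)v$.* The intervals are nested, so $|\mu(y)-\mu(y')|\le|w(y)-w(y')|$. Hence $\operatorname{Var}\mu\le\operatorname{Var}w$.

We bound $\operatorname{Var}w$ by a crossing argument of Berwald–Borell type. Since $w$ is concave, $Y(t)=\min\{y:w(y)\ge t\}$ is convex. With $\phi=Y^{-p-2}$,
$$\int w^ly^{-p-3}dy=\frac l{p+2}\int_0^\infty t^{l-1}\phi(t)\,dt\qquad(l=1,2,3).$$
Choose $a,b>0$ so that $\phi_0(t)=a(1+bt)^{-p-2}$ has the same moments of order $0$ and $1$ as $\phi$. By convexity of $Y$, the set $\{\phi\ge\phi_0\}$ is an interval, with endpoints $t_1\le t_2$.

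If $t_2=\infty$, then $\int(t-t_1)(\phi-\phi_0)=0$ forces $\phi=\phi_0$. Otherwise $\int(t-t_1)(t-t_2)(\phi-\phi_0)\le0$. In both cases $\int t^2\phi\le\int t^2\phi_0$. Computing the moments of $\phi_0$ gives
$$\mathbb Ew^2\le\frac{3p}{2(p-1)}(\mathbb Ew)^2,$$
that is, $\operatorname{Var}w\le(1+2/p)v$.

*Step 2: $\|z\|_p^2-(\mathbb Ez)^2\ge\operatorname{Var}\mu+3\kappa v$.* By scaling and Jensen's inequality, it suffices to prove $\|a+U\|_p^2\ge a^2+\kappa$ for $a\ge0$.

For $a\le1$, Jensen's inequality with weights $(1\pm a)/2$ gives
$$(p+1)\,\mathbb E|a+U|^p=\tfrac{1+a}2(1+a)^p+\tfrac{1-a}2(1-a)^p\ge(1+3a^2)^{p/2},$$
which suffices since $3\kappa\ge1$. For $a\ge1$, use $p\ge 6$, $\kappa\le 1$ and
$$\|a+U\|_6^6=a^6+5a^4+3a^2+\tfrac17\ge(a^2+1)^3.$$

Finally, $(t+1)/(t+3\kappa)$ is nondecreasing in $t\ge0$ and equals $\beta$ at $t=1+2/p$. So (5) and the two steps give (4). ∎

## 4. Deleting a coordinate, and the proof of Theorem 1

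**Proposition 9.** *Let $H$ be a maximizer with $h_i\le\frac12$. Let $H'\subset\mathbb R^{n-1}$ be its image under deletion of the $i$-th coordinate. Then $H'$ has codimension $d-1$, and*
$$A_p(H)\le T_p\,e^{\omega_p/p}A_p(H').$$
*For $p\ge25$, equality forces $Pe_i=\frac12(e_i\pm e_j)$ for some $j\ne i$.*

*Proof.* Write $h=h_i$ and $c=1-h$. If $h=0$ then $A_p(H)=A_p(H')$, so assume $h>0$. Deletion is injective on $H$, with Jacobian $\sqrt c$. Hence
$$\frac{A_p(H)}{A_p(H')}=c^{-1/2}e^{-L/p},\qquad L=p\log\frac{\int_H\exp(-\sum_{j\ne i}|x_j|^p)\,dx}{\int_H\exp(-\|x\|_p^p)\,dx}.\tag{6}$$

For $\theta>0$, substitute $x\mapsto x+\theta x_iPe_i$ in the numerator. This maps $H$ onto itself with determinant $1+\theta h$. Jensen's inequality gives
$$L\ge p\log(1+\theta h)+h-\sum_{j\ne i}\big\langle|x_j+\theta P_{ij}x_i|^p-|x_j|^p\big\rangle.$$
By (3), the linear Taylor terms in the sum add up to $p\theta\sum_{j\ne i}P_{ij}^2=p\theta hc$. Therefore
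$$L\ge p\log(1+\theta h)+h-p\theta hc-\sum_{j\ne i}R_j,\tag{7}$$
where
$$R_j=p(p-1)P_{ij}^2\int_0^\theta(\theta-t)Q_j(t)\,dt,\qquad Q_j(t)=\big\langle x_i^2|x_j+tP_{ij}x_i|^{p-2}\big\rangle.$$
Hölder's and Minkowski's inequalities, together with (3), give
$$Q_j(t)\le h^{2/p}\big(h_j^{1/p}+t|P_{ij}|h^{1/p}\big)^{p-2}\le h^{2/p}h_j^{2\alpha}(1+th)^{p-2}.\tag{8}$$

**Case 1: $p<18$.** Choose $\theta$ with $(1+\theta h)^p=1/c$. Integrating (8), with $h_j\le1$, gives $\sum_j R_j\le h^{-2\alpha}(h-p\theta hc)$. Since $p\theta h\ge-\log c$,
$$h-p\theta hc\le h+c\log c=\sum_{l\ge2}\frac{h^l}{l(l-1)}\le4h^2\cdot\frac{1-\log2}2\le0.154\cdot4h^2.$$
Thus (7) yields
$$L\ge-\log c-0.154\cdot4(h^{2-2\alpha}-h^2).$$
The function $h^{2-2\alpha}-h^2$ increases on $[0,\frac12]$, because $(1-\alpha)4^\alpha\ge1$ for $0\le\alpha\le\frac12$. Hence $4(h^{2-2\alpha}-h^2)\le4^\alpha-1\le2\alpha$, and $L\ge-\log c-\omega_p$. The claim follows from (6) and $c^{-\alpha}\le T_p$.

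**Case 2: $p\ge18$.** Put
$$\varepsilon=1-2h,\qquad\tau=2^{1/p}-1,\qquad\theta=2\tau.$$
Let $\iota=1$ if $p<25$, and $\iota=0$ otherwise. Let $\mathsf E$ denote the average over $s\in[0,\tau]$ with weight $\tau-s$, so that $\mathsf Es=\tau/3$.

We claim that whenever $j\ne i$ and $P_{ij}\ne0$,
$$\mathsf E\,[2Q_j(2s)]\le(1+\varepsilon+0.11\iota)\,\mathsf E(1+s)^{p-2}.\tag{9}$$
If $h_j<\frac12$, this follows from (8), with strict inequality. So suppose $y:=2h_j\ge1$, and put $\rho=|P_{ij}|/\sqrt{hc}\in(0,1]$. Then $2|P_{ij}|\le\rho$.

*Bounding $Q_j(0)$.* Since $I-P$ is positive semidefinite, $P_{ij}^2\le c(1-h_j)$. Therefore
$$1\le y\le2-\rho^2+\varepsilon.$$
Lemma 8, applied to $(x_i,x_j)$, and (3) give
$$2Q_j(0)\le\beta y^{2\alpha}+(1-\beta)\frac{\rho^2}y\le\beta\big(1+2\alpha(y-1)\big)+(1-\beta)\frac{\rho^2}y.$$
The last expression is convex in $y$, and it is at most $1$ at $y=1$. At $y=2-\rho^2+\varepsilon$ it is at most
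$$1+\varepsilon+(1-\rho^2)\Big[2\alpha\beta-\frac{2(1-\beta)}{2-\rho^2}\Big].$$
The bracket is at most $\frac4{K_p}-1-\frac{1-\beta}2\rho^2$.

The number $K_p$ increases with $p\geq 18$, since its derivative with respect to $1/p$ is $2-6\kappa\big(\log(p+1)-\frac p{p+1}\big)<0$. Also $K_{18}>3.27$ and $K_{25}>3.39$. Hence the bracket is at most $0.224-0.177\rho^2$ for $p\ge18$, and at most $0.18-0.19\rho^2$ for $p\ge25$. In both ranges,
$$2Q_j(0)\le1+\varepsilon+(1-\rho^2)B,\qquad B:=0.18(1-\rho^2)+0.05\iota.\tag{10}$$

*Bounding $Q_j(2s)$.* Convexity of $t^{p-2}$ gives both
$$(|x_j|+\rho s|x_i|)^{p-2}\le(1+\rho s)^{p-3}\big(|x_j|^{p-2}+\rho s|x_i|^{p-2}\big)$$
and
$$(1+s)^{p-2}\ge(1+\rho s)^{p-2}+(p-2)(1-\rho)s(1+\rho s)^{p-3}.$$
The first inequality implies $2Q_j(2s)\le(1+\rho s)^{p-3}(2Q_j(0)+\rho s)$. Combining this with the second and with (10),
$$2Q_j(2s)-(1+\varepsilon)(1+s)^{p-2}\le(1-\rho)(1+\rho s)^{p-3}\big[(1+\rho)B-(p-2)s\big].$$
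The factor $(1+\rho s)^{p-3}$ increases in $s$, while the bracket decreases. By Chebyshev's integral inequality, the average of the right side is at most
$$(1-\rho)\,\Xi\;\mathsf E(1+\rho s)^{p-3},\qquad\Xi=(1+\rho)B-\frac{(p-2)\tau}3.$$
Since $(1+\rho)(1-\rho^2)\le\frac{32}{27}$, we have $(1+\rho)B\le0.214+0.1\iota$. Also
$$\frac{(p-2)\tau}3\ge\frac{\log2}3\Big(1-\frac2p\Big)\Big(1+\frac{\log2}{2p}\Big),$$
which exceeds $0.205$ for $p\ge18$ and $0.215$ for $p\ge25$. So $\Xi<0.11\iota$, which proves (9). When $p\ge25$, (9) is strict unless $\rho=1$.

*Conclusion.* By Taylor's formula,
$$p(p-1)\int_0^\tau(\tau-s)(1+s)^{p-2}ds=1-p\tau\le1-\log2<0.31.$$
Since $2hc=(1-\varepsilon^2)/2$, inequality (9) gives
$$\sum_{j\neq i}R_j\le\frac{1-\varepsilon^2}2(1-p\tau)(1+\varepsilon+0.11\iota).$$
By concavity, $p\log(1+(1-\varepsilon)\tau)\ge(1-\varepsilon)\log2$. Now (7) yields
$$L\ge(1-\varepsilon)\log2+\frac{1-\varepsilon}2-\frac{1-\varepsilon^2}2-0.155(\varepsilon+0.11\iota)\ge\log2-2\varepsilon-\omega_p.$$
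By (6),
$$\frac{A_p(H)}{A_p(H')}\le T_p\,e^{\omega_p/p}\cdot\frac{e^{2\varepsilon/p}}{\sqrt{1+\varepsilon}}.$$
The last factor is less than $1$ for $0<\varepsilon\le1$.

For $p\ge25$, equality therefore requires $h=\frac12$, and $\rho=1$ for every $j\ne i$ with $P_{ij}\ne0$. This means $Pe_i=\frac12(e_i\pm e_j)$. ∎

**Proof of Theorem 1.** We induct on $d$. The cases $d=0$ and $k=0$ are trivial. Let $H$ be a maximizer with $d\ge1$.

If all $h_i>\frac12$, then Lemma 5 and (1) give $A_p(H)<M_p^d$. Otherwise, Proposition 9, Lemma 7 and the induction hypothesis give
$$A_p(H)\le M_pA_p(H')\le M_p^d,$$
and the first inequality is strict when $p<p_0$.

Suppose $p\ge p_0$ and equality holds. Then $Pe_i=\frac12(e_i\pm e_j)$, so $H=\operatorname{span}(e_i\pm e_j)\oplus H''$, where $H''\subset\mathbb R^{n-2}$ has codimension $d-1$. Since $A_p(H)=T_pA_p(H'')$, induction gives the stated form of $H$. Conversely, these subspaces attain $T_p^d$ by multiplicativity.

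For $p<p_0$, direct sums of $d$ diagonal hyperplanes of growing dimension give values tending to $G_p^d$. ∎

## 5. Proof of Theorem 2

Theorem 1 covers $p\ge p_0$, so let $p\in[2,p_0]$. All constants in this section are absolute.

For $H=a^\perp$ with $|a|=1$ we have $c_j=a_j^2$. We write $c=(c_j)$ and
$$A_p(H)=A_p(c)=\int_{\mathbb R}\prod_j\varphi_p(c_jt^2)\,dt,\qquad\varphi_p(u)=\hat f_p(\sqrt u).$$
Let $\mathbf u=(\frac1n,\dots,\frac1n)$ and $D_n(p)=A_p(\mathbf u)$.

The function $\cos\sqrt u$ has bounded derivatives of every order on $[0,\infty)$. Hence $\varphi_p(u)$ is smooth in $(p,u)$, and each of its partial derivatives is bounded. Uniformly in $p$, we have $\varphi_p'(0)<0$ and $\varphi_p(u)=O(1/u)$. Also $|\varphi_p(u)|<1$ for $u>0$. So $|\varphi_p(u)|\le(1+\epsilon_0u)^{-1}$ for some $\epsilon_0>0$.

If all $c_j\le\eta$, concavity of the logarithm then gives, for any index set $J$,
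$$\prod_{j\in J}|\varphi_p(c_jt^2)|\le(1+\epsilon_0\eta t^2)^{-\sum_{j\in J}c_j/\eta}.$$
This bound justifies all differentiations and limits under the integral below. In particular,
$$D_n(p)\to\int e^{\varphi_p'(0)t^2}dt=G_p.$$
The convergence holds in $C^1[2,p_0]$, because $|\partial_p\varphi_p(u)|\le Cu$.

**Step 1: normals with small coordinates.** The expression $\varphi_p'(u)\varphi_p(v)-\varphi_p(u)\varphi_p'(v)$ vanishes when $u=v$. It also vanishes when $p=2$, as $\varphi_2(u)=e^{-\pi u}$. So it equals $(p-2)(u-v)W_p(u,v)$, with $W$ bounded and jointly continuous.

Let $m_l$ denote the moments of $f_p$. Then
$$W_p(0,0)=\frac{(2\pi)^4}{12}\cdot\frac{m_4-3m_2^2}{p-2}.$$
This is negative on all of $[2,p_0]$, including the limiting value at $p=2$. Indeed, $m_4=3m_2^2$ at $p=2$, and with $b=1/p$,
$$\frac d{db}\log\frac{m_4}{m_2^2}=\sum_{l\ge1}\Big(\frac6{l+3b}-\frac1{l+b}-\frac5{l+5b}\Big)>0$$
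by strict concavity of $s\mapsto s/(l+sb)$.

We obtain $(\partial_i-\partial_j)A_p(c)=(p-2)(c_i-c_j)\Lambda_{ij}$, where
$$\Lambda_{ij}=\int t^4\,W_p(c_it^2,c_jt^2)\prod_{l\ne i,j}\varphi_p(c_lt^2)\,dt.$$
As $\max_l c_l\to0$, this tends to $W_p(0,0)\int t^4e^{\varphi_p'(0)t^2}dt<0$, uniformly in $p$ and $n$. So there are $\eta,C>0$ such that $-C\le\Lambda_{ij}<0$ whenever $\max_l c_l\le\eta$.

For such $c$, along the segment from $\mathbf u$ to $c$,
$$\frac d{ds}A_p\big(\mathbf u+s(c-\mathbf u)\big)=(p-2)\frac sn\sum_{i<j}(c_i-c_j)^2\Lambda_{ij}.$$
Consequently, for $p>2$, $\max_l c_l\le\eta$ and $c\ne\mathbf u$,
$$0<D_n(p)-A_p(c)\le C(p-2)|c-\mathbf u|^2.\tag{11}$$
Apply (11) in dimension $N>n$ to $(\frac1n,\dots,\frac1n,0,\dots,0)$. It shows that $D_n(p)$ is strictly increasing for $n\ge1/\eta$. Letting $N\to\infty$, it gives
$$0<G_p-D_n(p)\le C(p-2)/n.\tag{12}$$

**Step 2: for large $n$, every maximizer is one of the two candidates.** Suppose not. Then there is a sequence with $n\to\infty$ and $p\to p_*\in[2,p_0]$, together with maximizers $c_1\ge c_2\ge\cdots$ different from $\mathbf u$ and from $(\frac12,\frac12,0,\dots,0)$. We may assume that $c_1$ and $c_2$ converge. By (11) and (12),
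$$c_1>\eta,\qquad A_p(c)\ge G_p-C(p-2)/n.\tag{13}$$

Suppose $p_*=2$. Barthe's bound [Bar2], which is contained in (14) below, gives
$$\log A_p(c)\le-\alpha\sum_j(1-c_j)\log(1-c_j)\le\alpha(1-\eta^2/2).$$
But differentiating the formula for $G_p$ gives $\log G_p=\alpha+o(\alpha)$ as $p\to2$. This contradicts (13). So $p_*>2$.

Suppose $c_1\ge\frac12$ along a subsequence. Apply Proposition 9, with $H'=\mathbb R^{n-1}$. For $p\ge25$ it gives $A_p(c)<T_p$, contrary to maximality. For $p<25$ it contradicts (13), by the uniform gap in Lemma 7. So we may assume $c_1<\frac12$.

Lemma 5 and (1) now give $A_p(c)\le G_p\,(\psi_p(1/c_j)/G_p)^{c_j}$ for each $j$ with $c_j>0$. If $c_j\to c_*>0$, then (13) forces $\psi_{p_*}(1/c_*)\ge G_{p_*}$. By (1), this requires $c_*=\frac12$ and $p_*=p_0$. Hence $p\to p_0$ and $c_1\to\frac12$, while $c_2$ tends to $0$ or $\frac12$.

If $c_2\to0$, then
$$A_p(c)\to\int\varphi_{p_0}(t^2/2)\,e^{\varphi_{p_0}'(0)t^2/2}dt<\sqrt{T_{p_0}G_{p_0}}=G_{p_0}.$$
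Here the Cauchy–Schwarz inequality is strict because $f_{p_0}$ is not Gaussian. This contradicts (13).

If $c_2\to\frac12$, put $\sigma=1-c_1-c_2>0$. By (2), $\psi_{p_0}'(2)<0$. Since $\psi_p'(u)$ is jointly continuous, there is $\lambda>0$ such that eventually
$$c_j\log\frac{\psi_p(1/c_j)}{T_p}\le-\lambda\Big(\frac12-c_j\Big)\qquad(j=1,2).$$
Lemma 5 then gives
$$\log\frac{A_p(c)}{T_p}\le\sigma\Big(\log\frac{G_p}{T_p}-\lambda\Big).$$
The right side is eventually negative, contrary to maximality.

**Step 3: the threshold.** By Lemma 7, we can choose $\bar p<p_0$ so that $G_p-T_p$ has negative derivative on $[\bar p,p_0]$. The same lemma shows that $(G_p-T_p)/(p-2)$ has a positive lower bound on $(2,\bar p]$.

For large $n$, (12) therefore gives $D_n(p)>T_p$ on $(2,\bar p]$, and $D_n(p_0)<T_{p_0}$. By $C^1$ convergence, $D_n(p)-T_p$ is strictly decreasing on $[\bar p,p_0]$. Its unique zero is $p_n$. ∎

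## 6. Proof of Theorem 3

We adapt the method of [Vu] for the cube. His row-replacement argument is specific to the cube, and we use (3) in its place.

Sums over pairs below run over indices with $h_i,h_j>0$. Put
$$s_{ij}=\frac{P_{ij}^2}{h_ih_j},\qquad\mathcal E=\sum_{i,j}P_{ij}^2(1-s_{ij}).$$

We use two known results.

- By [Vu, Lemma 3.1], for every $z\in\mathbb R^n$,
$$J(z):=\log\det\big(P\operatorname{diag}(e^{z_i})|_H\big)-\sum_i h_iz_i\ \ge\ \sum_{i<j}P_{ij}^2\,\phi(|z_i-z_j|),$$
where $\phi(t)=t-1+e^{-t}$. Note that $\phi(t)\ge\frac12(1-e^{-t})^2$.
- By Talagrand's inequality [Ta], a random vector $Y$ whose relative entropy with respect to the standard Gaussian measure is $D$ can be coupled with a standard Gaussian vector $Z$ so that $\mathbb E|Y-Z|^2\le2D$.

We also use the following fact, here and in Section 7. Under the density $f_p$, the variable $-\log f_p$ has the Gamma law of shape $1/p$, and Gamma quantiles increase with the shape.

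**Step 1: a one-dimensional map.** Write $f_p=e^{-V}$. Let $X$ be the odd increasing map transporting the standard Gaussian density $\gamma$ to $f_p$. Put
$$\chi(y)=\sqrt{2\pi}\,X'(y)=e^{V(X(y))-y^2/2}.$$
The Gamma comparison gives $V(X(y))\le y^2/2$, so $0<\chi\le1$.

We claim that $|\chi'|\le1$. For $y>0$, with $V,V',f_p$ evaluated at $X(y)$,
$$\frac{\chi'}\chi+y=\frac{\gamma(y)}{\int_y^\infty\gamma}\cdot\frac{V'\int_{X(y)}^\infty f_p}{f_p}.$$
The first factor lies in $[y,y+1]$. The second lies in $[V/(1+V),1]$, by integration by parts and $0\le V''/V'^2\le1/V$. Thus $-y/(1+V)\le\chi'/\chi\le1$. Since $e^V/(1+V)$ increases in $V$, we also have $\chi y/(1+V)\le y/(1+y^2/2)\le1$. This proves the claim.

Let $v_p$ be the Gaussian variance of $\chi$. It is positive for $p>2$ and continuous in $p$. It has a positive limit as $p\to\infty$, since then $\chi(y)\to e^{-y^2/2}$. Hence $\inf_{p\ge p_1}v_p>0$.

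**Step 2: a deficit in Barthe's bound.** For every $H$ we show
$$\delta:=-\alpha\sum_i h_i\log h_i-\log A_p(H)\ge\frac{v_p}{12}\,\mathcal E.\tag{14}$$
Discard the coordinates with $h_i=0$. Let $x\in H$ have density $\prod_i f_p(x_i)/A_p(H)$. Define $\eta_i,y_i,z_i$ by
$$x_i=h_i^{1/p}X(\eta_i),\qquad y_i=\sqrt{h_i}\,\eta_i,\qquad e^{z_i}=\frac{dy_i}{dx_i}=\frac{h_i^\alpha}{X'(\eta_i)}.$$
Then $f_p(x_i)=(\gamma(\eta_i)e^{z_i}h_i^{-\alpha})^{h_i}$.

The map $x\mapsto Py$ is strictly monotone on $H$, hence injective. By change of variables, the relative entropy of $Py$ with respect to the standard Gaussian measure on $H$ equals
$$\delta-\mathbb EJ(z)-\tfrac12\mathbb E|y-Py|^2.$$
Talagrand's coupling thus gives a standard Gaussian vector $Z$ in $H$ with
$$\delta\ge\mathbb EJ(z)+\tfrac12\mathbb E|y-Z|^2.$$
Put $g_i=Z_i/\sqrt{h_i}$. Since $\sum_{j\ne i}P_{ij}^2\le h_i$,
$$\delta\ge\frac12\sum_{i<j}P_{ij}^2\,\mathbb E\Big[(1-e^{-|z_i-z_j|})^2+(\eta_i-g_i)^2+(\eta_j-g_j)^2\Big].$$

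Fix a pair, say with $h_i\le h_j$, and put $t=(h_i/h_j)^\alpha$. The numbers $t\chi(\eta_j)$ and $\chi(\eta_i)$ lie in $(0,1]$ and have ratio $e^{z_i-z_j}$. So they differ by at most $1-e^{-|z_i-z_j|}$. As $\chi$ is $1$-Lipschitz, the expectation above is at least
$$\tfrac13\mathbb E\big(\chi(g_i)-t\chi(g_j)\big)^2\ge\tfrac13\mathbb E\operatorname{Var}\big(\chi(g_i)\mid g_j\big)\ge\tfrac13(1-s_{ij})v_p.$$
The last step follows by Hermite expansion, because $g_i,g_j$ are standard Gaussians with squared correlation $s_{ij}$. This proves (14).

**Step 3: integrality.** Let $H$ be a maximizer, and let $C$ denote constants depending only on $p_1$. Fix $i$ with $h_i>0$, and put
$$t_j=P_{ij}^2/h_i^2=s_{ij}h_j/h_i.$$
Then $\sum_jt_j=1/h_i$.

By (3), $s_{ij}\le\min(h_i/h_j,h_j/h_i)^{2\alpha}$. If $s_{ij}\ge\frac12$, it follows that $|\log t_j|\le(1+\frac1{2\alpha})\log(1/s_{ij})$, and so $|t_j-1|\le Ct_j(1-s_{ij})$. If $s_{ij}<\frac12$, then $t_j\le2t_j(1-s_{ij})$. Summing over $j$,
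$$h_i^2\operatorname{dist}(1/h_i,\mathbb Z)\le C\sum_jP_{ij}^2(1-s_{ij}).\tag{15}$$

Let $\ell(h)=h\log m+(1-mh)\log(1+1/m)$. This is the chord of $-h\log h$ through $h=\frac1{m+1}$ and $h=\frac1m$, and
$$\sum_{i=1}^n\ell(h_i)=\log\big(m^{k-r}(m+1)^r\big).$$
Outside $[\frac1{m+1},\frac1m]$ we have $-h\log h\le\ell(h)$. Inside,
$$-h\log h-\ell(h)\le\frac{m+1}2\Big(h-\frac1{m+1}\Big)\Big(\frac1m-h\Big)\le\frac{h^2}{2m}\operatorname{dist}(1/h,\mathbb Z).$$
Together with (14) and (15), this gives
$$\log A_p(H)\le\alpha\log\big(m^{k-r}(m+1)^r\big)-\Big(\frac{v_p}{12}-\frac Cm\Big)\mathcal E.$$

The subspaces described in the theorem attain the first term on the right. So for $m\ge m_0$ we obtain the stated maximum, and $\mathcal E=0$.

When $\mathcal E=0$, any two nonzero vectors $Pe_i$ are parallel or orthogonal. By (3), parallel ones have equal length. Thus $H$ is spanned by $k$ disjointly supported vectors with entries in $\{0,\pm1\}$. If their supports have sizes $n_1,\dots,n_k$, then $A_p(H)=\prod_a n_a^\alpha$. Subject to $\sum_a n_a\le n$, this is maximal only for the stated sizes. ∎

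## 7. Proof of Theorem 4

The proof is a transport argument in the spirit of [Bar1]. By continuity, it suffices to compare exponents $1<q<r<\infty$. We may delete any coordinate that vanishes identically on $H$. Scalar maps will act on vectors coordinatewise.

For $z\in H$ put
$$F_q(z)=\max\Big\{\prod_j f_q(u_j):Pu=z\Big\}=f_q\big(\|z\|_{PB_q^n}\big).$$
Then $\int_HF_q=|PB_q^n|/|B_q^k|$.

Let $\Phi(t)=\operatorname{sgn}(t)|t|^{1/(q-1)}$. The maximum defining $F_q(z)$ is attained at a unique $u$, characterized by the Lagrange condition $\Phi^{-1}(u)\in H$. So $x\mapsto P\Phi(x)$ is a bijection of $H$, and
$$F_q(P\Phi(x))=\prod_jf_q(\Phi(x_j)).$$

Let $H_0$ be the set of points of $H$ with no zero coordinate. Its complement is a finite union of relatively open subsets of proper subspaces, one for each zero pattern. The map $P\Phi$ is smooth on each of these sets, so their images have measure zero.

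By the Cauchy–Binet formula,
$$\det\big(P\operatorname{diag}(t_j)|_H\big)=\sum_{|I|=k}\pi_I\prod_{j\in I}t_j,$$
with coefficients $\pi_I\ge0$ depending only on $H$. Writing $u=\Phi(x)$ and changing variables,
$$\int_HF_q=\int_{H_0}\prod_{j=1}^n f_q(u_j)\sum_I\pi_I\prod_{j\in I}\Phi'(x_j)\,dx.\tag{16}$$

Let $S$ be the odd increasing map transporting $f_q$ to $f_r$, so that $f_r(S)S'=f_q$. Since $1/r<1/q$, the comparison of Gamma quantiles gives $f_r(S(t))\ge f_q(t)$ for all $t$.

The map $x\mapsto PS(\Phi(x))$ is strictly monotone on $H$, hence injective. Also $F_r(PS(u))\ge\prod_j f_r(S(u_j))$. Therefore
$$\begin{aligned}\int_HF_r&\ge\int_{H_0}\prod_{j=1}^nf_r(S(u_j))\sum_I\pi_I\prod_{j\in I}S'(u_j)\Phi'(x_j)\,dx\\&=\int_{H_0}\sum_I\pi_I\prod_{j\in I}f_q(u_j)\Phi'(x_j)\prod_{j\notin I}f_r(S(u_j))\,dx.\end{aligned}$$
Since $f_r(S(u_j))\ge f_q(u_j)$, this is at least the right side of (16). Thus $\int_HF_r\ge\int_HF_q$.

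The last assertion of the theorem follows because the ratio equals $1$ at $q=2$. ∎

## References

- [Ba1] K. Ball, *Cube slicing in $\mathbb R^n$*, Proc. Amer. Math. Soc. 97 (1986).
- [Ba2] K. Ball, *Logarithmically concave functions and sections of convex sets in $\mathbb R^n$*, Studia Math. 88 (1988).
- [Ba3] K. Ball, *Volumes of sections of cubes and related problems*, Lecture Notes in Math. 1376 (1989).
- [Bar1] F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
- [Bar2] F. Barthe, *Extremal properties of central half-spaces for product measures*, J. Funct. Anal. 182 (2001).
- [BN] F. Barthe and A. Naor, *Hyperplane projections of the unit ball of $\ell_p^n$*, Discrete Comput. Geom. 27 (2002).
- [BE] S. Brazitikos and A. Eskenazis, *The dimension-free threshold for maximal sections of $\ell_p$*, arXiv:2611.07619.
- [ENT] A. Eskenazis, P. Nayar and T. Tkocz, *Resilience of cube slicing in $\ell_p$*, Duke Math. J. 173 (2024).
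- [Iv] G. Ivanov, *The maximal volume of projections of the cross-polytope*, arXiv:2607.12072.
- [IT] G. Ivanov and I. Tsiutsiurupa, *On the volume of sections of the cube*, arXiv:2004.02674.
- [Kö] H. König, *On maximal hyperplane sections of the unit ball of $l_p^n$ for $p>2$*, arXiv:2409.06432.
- [MP] M. Meyer and A. Pajor, *Sections of the unit ball of $\ell_p^n$*, J. Funct. Anal. 80 (1988).
- [NT] P. Nayar and T. Tkocz, *Extremal sections and projections of certain convex bodies: a survey*, arXiv:2210.00885.
- [Ol] K. Oleszkiewicz, *On $p$-pseudostable random variables, Rosenthal spaces and $l_p^n$ ball slicing*, Lecture Notes in Math. 1807 (2003).
- [Ta] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).
- [Vu] Vu Khac Ky, *Maximal sections of the cube*, arXiv:2611.30144.
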